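\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\toll}{\operatorname{toll}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\exc}{\operatorname{exc}}

\title{\bf\boldmath The Integrality Ratio of the $s$-$t$-Path TSP is $\frac32$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $s$-$t$-path TSP asks for a shortest path from $s$ to $t$ through all points of a finite metric space.
We prove the conjecture that its natural LP relaxation has integrality ratio exactly $\frac32$. The best previous upper bound was $1.5273$.
The proof gives a deterministic polynomial-time algorithm.
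We repair the narrow cuts of an LP solution $x$ by a vector $r\le x$ with minimum total weight.
The dual of this covering problem cuts the instance into regions.
We choose spanning trees in which some of the regions are connected, and we pay for $r$ by deleting tree edges between these regions.

\medskip\noindent
{\bf keywords:} traveling salesman problem, $s$-$t$-path TSP, integrality ratio, narrow cuts
\end{abstract}

\section{Introduction}

An instance of the $s$-$t$-path TSP consists of a finite metric space $(V,c)$ and two distinct points $s,t\in V$.
One seeks a cheapest Hamiltonian path from $s$ to $t$.
Equivalently, one seeks a cheapest \emph{$\{s,t\}$-tour}: a connected multigraph on $V$ whose vertices of odd degree are $s$ and $t$.
Such a multigraph can be traversed and shortcut to a Hamiltonian path at no extra cost.

A basic question is how far the optimum can be from the value of the natural LP relaxation.
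Simple examples show that the ratio can approach $\frac32$, and this has been conjectured to be the worst case
(see Seb\H{o} and van Zuylen [2019] and Traub and Vygen [2019b]). We prove this conjecture.

\subsection{Previous Work}

Hoogeveen [1991] showed that the algorithm of Christofides [1976] has ratio $\frac53$ for paths.
An, Kleinberg and Shmoys [2015] obtained $\frac{1+\sqrt5}{2}$ with respect to the LP by decomposing an LP solution into spanning trees.
The bound was lowered to $1.6$ by Seb\H{o} [2013] and to $1.599$ by Vygen [2016].
Gottschalk and Vygen [2018] reached $1.566$ with a structured decomposition that generalizes a theorem of Gao [2013].
Seb\H{o} and van Zuylen [2019] combined this decomposition with the deletion of tree edges and obtained $\frac32+\frac1{34}$.
Finer analyses of their algorithm gave $1.5284$ (Traub and Vygen [2019b]) and $1.5273$ (Zhong [2020]), the best bound known so far.
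For graph metrics the integrality ratio is exactly $\frac32$ (Seb\H{o} and Vygen [2014]).

A second line of work uses dynamic programming. It led to the approximation ratios $\frac32+\epsilon$ (Traub and Vygen [2019a]) and $\frac32$ (Zenklusen [2019]).
A ratio marginally below $\frac32$ follows from Traub, Vygen and Zenklusen [2020] together with Karlin, Klein and Oveis Gharan [2021].
These guarantees are relative to an optimum tour and do not bound the integrality ratio. Ours is relative to the LP, where $\frac32$ is best possible.

\subsection{Notation and Preliminaries}

Let $n:=|V|$. For $U\subseteq V$, the sets $E[U]$ and $\delta(U)$ consist of the edges with two endpoints and with one endpoint in $U$, respectively.
We write $x(F):=\sum_{e\in F}x_e$, $c(x):=\sum_e c(e)x_e$, and $a^+:=\max\{a,0\}$.
The bracket $[P]$ is $1$ if the statement $P$ holds and $0$ otherwise.
The LP relaxation is
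\begin{equation}\label{lp}
\begin{array}{rcll}
\multicolumn{4}{l}{\min\ c(x)\quad\text{subject to}\quad x\ge0\quad\text{and}}\\[1mm]
x(\delta(U))&\ge&2&(\emptyset\ne U\subsetneq V,\ |U\cap\{s,t\}|\text{ even})\\
x(\delta(U))&\ge&1&(U\subsetneq V,\ |U\cap\{s,t\}|\text{ odd})\\
x(\delta(v))&=&2&(v\in V\setminus\{s,t\})\\
x(\delta(v))&=&1&(v\in\{s,t\}).
\end{array}
\end{equation}
We fix a feasible solution $x$ and let $E$ be its support.
The constraints imply $x(E)=n-1$ and $x(E[K])\le|K|-1$ for $\emptyset\neq K\subseteq V$.
If $s,t\notin K$, then $|K|-x(E[K])=\frac12x(\delta(K))$.

We assume that $\delta(s)$ and $\delta(t)$ are two distinct single edges, each with $x$-value $1$ and cost $0$.
This is achieved by attaching new terminals to $s$ and $t$. Deleting them from a tour gives a tour of the original instance.

An \emph{$s$-$t$-set} is a set $U$ with $s\in U\subseteq V\setminus\{t\}$. Its \emph{deficiency} is
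\[ d(U):=1-\tfrac12x(\delta(U))\le\tfrac12 . \]
For $s$-$t$-sets $U\subsetneq U'$, the constraint $x(\delta(U'\setminus U))\ge2$ reads
\begin{equation}\label{pair}
x(\delta(U)\cap\delta(U'))\le1-d(U)-d(U').
\end{equation}
The cut $\delta(U)$ is \emph{narrow} if $d(U)>0$. We use two known results.

\begin{lemma}[An, Kleinberg and Shmoys {[2015]}]\label{chain}
The $s$-$t$-sets with positive deficiency form a chain, which can be found in polynomial time.
\end{lemma}

\begin{lemma}[Edmonds and Johnson {[1973]}]\label{join}
Let $y\in\mathbb{R}^E_{\ge0}$ with $y(\delta(U))\ge1$ for all $\emptyset\ne U\subsetneq V$, let $c'\in\mathbb{R}^E_{\ge0}$, and let $T\subseteq V$ have even size.
Then one can find in polynomial time a set $J\subseteq E$ with $c'(J)\le c'(y)$ whose set of odd-degree vertices is $T$.
\end{lemma}

\subsection{Our Contribution}

\begin{theorem}\label{main}
Given a feasible solution $x$ of \eqref{lp} and nonnegative edge costs $c$,
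one can compute in polynomial time an $\{s,t\}$-tour of cost at most $\frac32c(x)$.
\end{theorem}

The triangle inequality is not needed here. The known lower bound and the separation theorem for polyhedra therefore give:

\begin{corollary}
The integrality ratio of \eqref{lp} is $\frac32$.
For every feasible solution $x$, the vector $\frac32x$ dominates a convex combination of incidence vectors of $\{s,t\}$-tours.
\end{corollary}

Wolsey [1980] paid for parity correction with $\frac12x$. For paths this vector is too small on the narrow cuts.
Like An, Kleinberg and Shmoys [2015], we add a vector $r$ that repairs them, which leaves $x-r$ for connectivity.
To manage with this budget we use the idea of Seb\H{o} and van Zuylen [2019] to delete tree edges, which parity correction will often replace for free.
As in Gao [2013] and Gottschalk and Vygen [2018], our trees connect certain sets between narrow cuts, and narrower cuts are used more often.

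Three ingredients are new.
First, $r$ has minimum total weight, so one edge may repair many cuts, and duality reduces the chain to a subchain of nearly disjoint cuts.
Second, a deleted edge need not be the only tree edge in a narrow cut.
Third, a cost-dependent 3-coloring decides where to delete.

Section \ref{sec:alg} describes the algorithm.
Section \ref{sec:analysis} proves Theorem \ref{main}, one cost threshold at a time, up to an inequality that we verify in Section \ref{sec:balance}.

\section{The Algorithm}\label{sec:alg}

\subsection{Repairing the Narrow Cuts}

\begin{lemma}\label{cover}
One can compute in polynomial time a vector $0\le r\le x$ and narrow cuts $B_j=\delta(U_j)$, with
$\{s\}=U_0\subsetneq\dots\subsetneq U_\ell=V\setminus\{t\}$, such that
\begin{enumerate}\itemsep0pt
\item[(a)] $r(\delta(U))\ge d(U)$ for all $s$-$t$-sets $U$, with equality for $U_0,\dots,U_\ell$;
\item[(b)] every edge $e$ with $r_e>0$ belongs to some $B_j$;
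\item[(c)] every edge $e$ that belongs to more than one $B_j$ has $r_e=x_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimize $r(E)$ subject to $0\le r\le x$ and $r(\delta(U))\ge d(U)$ for all narrow cuts. The vector $x$ is feasible.
By Lemma \ref{chain}, the narrow cuts containing a given edge are consecutive, so the constraint matrix is totally unimodular.
Hence we can compute an integral optimum dual solution. It has variables $\mu_C\ge0$ for the cuts and $\xi_e\ge0$ for the upper bounds,
and constraints $\sum_{C\ni e}\mu_C\le1+\xi_e$.
Let the $B_j$ be the cuts with $\mu_C\ge1$. Complementary slackness gives (a), (b) and (c).
The edge in $\delta(s)$ has $r_e>0$ and, by \eqref{pair}, lies in no other narrow cut. So $\delta(s)$ is among the $B_j$, and likewise $\delta(t)$.
\end{proof}

We call $B_0,\dots,B_\ell$ the \emph{witnesses} and $I_j:=U_j\setminus U_{j-1}$ ($j=1,\dots,\ell$) the \emph{regions}.
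We picture the sequence
\begin{equation}\label{seq}
B_0,\ I_1,\ B_1,\ \dots,\ I_\ell,\ B_\ell
\end{equation}
from left to right, and put
\[ d_j:=d(U_j),\qquad \bar d_j:=\min\{d_j,\tfrac14\},\qquad M_j:=4\bar d_j,\qquad y:=\tfrac12x+r,\qquad w:=x-r. \]
A witness $B_j$ is \emph{critical} if $d_j>\frac13$. Note that $y+w=\frac32x$ and that $y$ satisfies the assumption of Lemma \ref{join}.

The edges in $B_{j-1}\cap B_j$ \emph{jump} the region $I_j$, and $\omega(I_j)$ denotes their total $x$-value.
An edge is \emph{long} if it jumps some region, and \emph{short} otherwise.
Long edges have $r_e=x_e$, $w_e=0$ and $2y_e=3x_e$.
In particular, the long edges in $B_j$ have total $x$-value at most $d_j$. With \eqref{pair} we get
\begin{equation}\label{omega}
\omega(I_j)\le\min\{d_{j-1},\,d_j,\,1-d_{j-1}-d_j\}\le\tfrac13 .
\end{equation}
Every witness contains a short edge. Every region $I$ induces a connected subgraph, because $x(\delta(I))<4$. So the short edges connect $V$.

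\subsection{Deleting Edges}

The next lemma adapts the reconnection argument of Seb\H{o} and van Zuylen [2019]; see also Traub [2020].
Let $S$ be a spanning tree. Suppose that some edges $g$ of its $s$-$t$-path, the \emph{marks}, are given prices $0\le\pi(g)\le c(g)$.
For $\tau\ge0$, let $N^\tau$ be the number of marks of price greater than $\tau$.
Let $N^\tau_e$ be the number of those that lie on the path in $S$ between the endpoints of $e$. Define
\[ \gain(\tau):=N^\tau-\sum_{e\in E}2y_e\,(N_e^\tau-1)^+ . \]

\begin{lemma}\label{delete}
One can compute in polynomial time an $\{s,t\}$-tour of cost at most
$c(S)+c(y)-\int_0^\infty\gain(\tau)\,d\tau$.
\end{lemma}

\begin{proof}
For $e\in E$, let $D_e$ consist of the marks on the tree path of $e$, except for one of highest price.
For a mark $g$ let $u_g:=\sum_{e:g\in D_e}2y_e$, and let $D$ be the set of marks with $u_g\le1$.
Apply Lemma \ref{join} with $c'(e):=c(e)+2c(D_e\cap D)$ to find a set $J$ such that exactly $s$ and $t$ have odd degree in the disjoint union of $S\setminus D$ and $J$.
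For each $e\in J$ add two copies of $D_e\cap D$.

The result is connected. Indeed, the fundamental cut of any $g\in D$ separates $s$ from $t$ and avoids $S\setminus D$, so it contains an edge $e\in J$.
The circuit in $S\cup\{e\}$ contains $g$, and at most one of its edges is missing in the result. (If $e=g$, there is nothing to show.)

The cost is at most $c(S)-c(D)+c'(y)=c(S)+c(y)-\sum_{g\in D}c(g)(1-u_g)$.
The last sum is at least $\sum_{g}\pi(g)(1-u_g)=\int_0^\infty\gain(\tau)\,d\tau$, where $g$ now ranges over all marks.
\end{proof}

\subsection{Choosing the Tree and the Marks}\label{sec:tree}

The \emph{price} of a witness is the minimum cost of a short edge in it.
The price of a region $I$ is the least $\tau$ such that the short edges of cost at most $\tau$ contain a path from the left of $I$ to the right of $I$.
We describe a random experiment whose three random choices are independent.

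\begin{enumerate}
\item Choose $\theta\in(0,1]$ uniformly. The witness $B_j$ is \emph{present} if $\theta\le M_j$, and \emph{absent} otherwise.
Critical witnesses, including $B_0$ and $B_\ell$, are always present.
The regions between two consecutive present witnesses form a \emph{block}. Its price is the highest price of its regions.

\item Scan the blocks by nonincreasing price, breaking ties in a fixed way.
Give each block the first of three colors that differs from the colors of the nearest already colored blocks on its left and on its right.

\item Choose uniformly one of the six nonempty proper subsets of the colors. The blocks with these colors are \emph{closed}, and the others are \emph{open}.

\item Toss one fair coin. On heads \emph{select} the first region of every closed block, and on tails the last one.
A \emph{core} is a maximal union of consecutive selected regions with no critical witness between any two of them.

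\item Let $S$ be a cheapest spanning tree of short edges in which every core induces a subtree.
It consists of minimum spanning trees of the cores and a minimum spanning tree of the graph in which each core is contracted.

\item Remove the cores, with the witnesses inside them, from the sequence \eqref{seq}. The remaining intervals are the \emph{windows}.
The \emph{candidates} are the regions of open blocks and the critical witnesses; each of them lies in a window.
In every window that has candidates, take one of highest price $\pi$.
Mark an edge $g$ of the $s$-$t$-path in $S$ with $c(g)\ge\pi$ that has an endpoint in this region, or belongs to this witness. Set $\pi(g):=\pi$.
\end{enumerate}

The edge in Step 6 exists by the definition of the prices. Different windows get different marks, since no edge of $S$ jumps a core.

The coloring has the following property. At any time during Step 2, two consecutive colored blocks have different colors,
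and the first block that is later colored between them gets the third color. In particular, adjacent blocks have different colors.
Given $\theta$, each block is closed with probability $\frac12$. For two blocks of different colors,
\begin{equation}\label{prob}
\Pr(\text{open, closed})=\Pr(\text{closed, open})=\tfrac13,\qquad \Pr(\text{both open})=\Pr(\text{both closed})=\tfrac16 .
\end{equation}

For a region $I$, consider the probability that $I$ is the first region of a core and the probability that it is the last one. Let $p(I)$ be the larger of the two.
Given $\theta$, a region is selected with probability $0$, $\frac14$ or $\frac12$ if none, one or both of its witnesses are present. Hence
\begin{equation}\label{pbound}
p(I_j)\le\bar d_{j-1}+\bar d_j\le\tfrac12 .
\end{equation}

The experiment has $O(n)$ different outcomes. Our algorithm applies Lemma \ref{delete} to each of them and returns the cheapest tour.

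\section{Analysis of the Approximation Ratio}\label{sec:analysis}

Fix a threshold $\tau\ge0$. Let $A$ be the set of short edges of cost at most $\tau$.
The vertex sets of the components of $(V,A)$ are the \emph{clusters}, and $k$ is their number.
Every cluster meets a consecutive set of regions. We need some terminology.

\begin{itemize}\itemsep2pt
\item $\nu_j$ is the number of clusters with vertices on both sides of $B_j$. The witness is \emph{heavy} if $\nu_j=0$, i.e., if its price exceeds $\tau$. Note that $\nu_0=\nu_\ell=1$.

\item $\lambda(I)$ is the number of clusters with vertices both to the left and to the right of the region $I$.
The region is \emph{broken} if $\lambda(I)=0$, i.e., if its price exceeds $\tau$. Both regions next to a heavy witness are broken.
An unbroken region is \emph{full} if it is contained in a cluster, and \emph{mixed} otherwise.

\item A \emph{part} of a region $I$ is a nonempty intersection $K$ of $I$ with a cluster. We write $\kappa(K)$ for the number of components of $(K,A\cap E[K])$.

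\item Removing the broken regions from \eqref{seq} leaves intervals that we call \emph{gaps}.
The first and the last witness of a gap are its \emph{ends}; they may coincide.
A gap is \emph{outer} if it contains $B_0$ or $B_\ell$, and \emph{inner} otherwise.

\item A \emph{run} $R$ is a maximal sequence of consecutive full regions, together with the witnesses next to them. Its regions lie in one cluster.
An edge \emph{spans} $R$ if it jumps a region of $R$ and has no endpoint in this cluster. It then belongs to all witnesses of $R$.
Let $\omega_R$ be the total $x$-value of these edges.

\item If a gap $G$ contains a run, $\omega_G$ is the total $x$-value of the edges that span all runs of $G$.
Otherwise $\omega_G$ is the maximum of $\omega(I)$ over the regions of $G$ (zero if there is none). By \eqref{omega}, $\omega_G\le\frac13$.
\end{itemize}

A minimum spanning tree of short edges has $k-1$ edges outside $A$. We first bound how many more $S$ has. Let
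\[
\exc:=\sum_{j=1}^{\ell}\Bigl(p(I_j)\!\!\sum_{K\text{ part of }I_j}\!\!(\kappa(K)-1)+(\bar d_{j-1}+\bar d_j)(\lambda(I_j)-1)^+\Bigr)
+\frac16\sum_{B_j\text{ critical}}(\nu_j-1)^+ .
\]

\begin{lemma}\label{treecost}
$\Ex|S\setminus A|\le k-1+\exc$.
\end{lemma}

\begin{proof}
For a core $J$ and a cluster $W$ meeting it, let $\kappa(W\cap J)$ count the components of $A$ on $W\cap J$.
Inside $J$, the tree has $\sum_W\kappa(W\cap J)-1$ edges that are not in $A$.
The number of its other edges not in $A$ is one less than the number of components of the bipartite incidence graph of clusters and cores.
Every cluster meets consecutive cores. So this graph has cycle rank $\sum(m_{JJ'}-1)^+$,
where the sum is over consecutive cores $J,J'$, and $m_{JJ'}$ clusters meet both. Counting its vertices and edges gives
\[ |S\setminus A|=k-1+\sum_{W\cap J\ne\emptyset}(\kappa(W\cap J)-1)+\sum_{J,J'}(m_{JJ'}-1)^+ . \]

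To bound the first sum, fix $W$ and call the components of its parts \emph{pieces}.
Independently of the random choices, connect the pieces by a tree of edges of $A$, rooted at a piece in the leftmost region that $W$ meets.
The parent of a piece lies in an adjacent region.
Exempt the root, and in every other region that $W$ meets exempt one piece whose parent is to the left.
Each component on $W\cap J$ contains the root or a piece whose parent is outside $J$, and at most one such piece in $J$ is exempt.
A piece in $I$ lies in a core that misses its parent with probability at most $p(I)$.
A part $K$ has $\kappa(K)-1$ pieces that are not exempt. This gives the first term of $\exc$.

For the second sum, note that $m_{JJ'}\le\lambda(I)$ for every region $I$ between $J$ and $J'$.
Let $H$ and $H'$ be the blocks containing the last region of $J$ and the first region of $J'$.
If there are blocks between them, these are open. We then charge half of the term to the region just after $H$ and half to the region just before $H'$.
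Otherwise $H$ and $H'$ share a witness $B_j$. If a region next to $B_j$ is not selected, we charge the term to it.
If both are selected, then $B_j$ is critical and $m_{JJ'}=\nu_j$; this has probability at most $\frac16$.
By \eqref{prob}, a region receives a half charge via its witness $B_j$ with probability $\frac13M_j$, and a whole charge with probability at most $\frac16\cdot\frac12M_j$.
The total weight is at most $\frac14M_j=\bar d_j$.
\end{proof}

Next we estimate the gain. The following quantities are functions of $\theta$.

\begin{definition}
Let $G$ be an inner gap. Its \emph{benefit} $b_G$ is $0$, $\frac13$ or $\frac12(1-\omega_G)$ if none, exactly one or at least two of its witnesses are present.
The first witness of a run $R$ in $G$ has \emph{toll} $\frac34\omega_R$ if the first present witness of $G$ is a later witness of $R$.
Symmetrically, the last witness of $R$ has toll $\frac34\omega_R$ if the last present witness of $G$ is an earlier witness of $R$.
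All other tolls are zero, and $\toll_G$ is the sum of the tolls in $G$.
\end{definition}

Note that $b_G\ge\frac13$ whenever a witness of $G$ is present. Put
\[ \Gamma:=\tfrac12\,[\text{some region is broken}]+\sum_{G\text{ inner}}\Ex(b_G-\toll_G)+\sum_{B_j\text{ heavy, critical}}(d_j-\tfrac13). \]

\begin{lemma}\label{gain}
$\Ex\gain(\tau)\ge\Gamma-\sum_{I\text{ not full}}\omega(I)$.
\end{lemma}

\begin{proof}
Condition on $\theta$. Call a mark, and its window, \emph{active} if its price exceeds $\tau$.
Let $H_1,\dots,H_q$ be the blocks that contain a broken region, from left to right. If $q=0$, then $\gain(\tau)=\Gamma=0$, so let $q\ge1$.
Let $G_i$ be the gap between the last broken region of $H_i$ and the first broken region of $H_{i+1}$.
These are exactly the inner gaps with a present witness.
Let $h_i:=1$ if the left witness of $H_i$ is heavy and critical, and $h_i:=0$ otherwise. If $h_i=1$, then $H_{i-1}$ and $H_i$ are adjacent.

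\medskip\noindent\emph{Counting the active marks.}
For $i<q$ we say that \emph{event $i$} occurs in each of the following cases:
\begin{enumerate}\itemsep0pt
\item[(E1)] $H_i$ is open and $H_{i+1}$ is closed;
\item[(E2)] both are open, and they are not adjacent;
\item[(E3)] both are closed, and $h_{i+1}=1$.
\end{enumerate}
Event $q$ occurs if $H_q$ is open.
The blocks $H_i$ are colored before all others, so \eqref{prob} applies to $H_i$ and $H_{i+1}$.
In case (E2), some block between them has the third color and is therefore closed.

A window is active if and only if it contains an open $H_i$ or a heavy critical witness.
Thus the active windows correspond, in order, to the events that occur:
take the last open $H_i$ in the window, or else its heavy critical witness, which gives (E3). Hence
\begin{equation}\label{count}
\Ex N^\tau=\tfrac12+\sum_{i<q}\bigl(\tfrac13+\tfrac16\,[G_i\text{ has at least two present witnesses}]+\tfrac16h_{i+1}\bigr).
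\end{equation}

\noindent\emph{Segments.}
The active marks cut $S$ into subtrees, which we call \emph{segments} and order from $s$ to $t$.
Every cluster lies in one segment. Otherwise we could exchange an active mark, which is not inside a core, for a cheaper edge of $A$.
So a region $I$ that is selected or full lies in one segment.
As no tree edge jumps $I$, all earlier segments are to the left of $I$ and all later ones are to the right.
For the same reason, an active mark precedes the segment of $I$ if and only if its candidate is to the left of $I$.

An edge $e$ \emph{skips} an event if the segment following its mark lies strictly between the segments of the endpoints of $e$.
Then $e$ skips exactly $(N_e^\tau-1)^+$ events, and it never skips event $q$.
Every skipped segment contains a core. So only long edges skip events, and these have $2y_e=3x_e$.

In case (E2), the segment in question contains a selected region of $G_i$ and all full regions of $G_i$, together with the clusters of the latter.
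The edges that skip this event therefore have $x$-value at most $\omega_{G_i}$.
This reduces the expected gain by at most $3\cdot\frac16\omega_{G_i}$, as provided for in $b_{G_i}$.

\medskip\noindent\emph{Cases (E1) and (E3).}
Suppose that $e$ skips event $i-1$ in one of these cases. The skipped segment contains the selected region of $H_i$.
So $e$ jumps this region, and spans its run if it is full. Moreover $i<q$, since the segment is not the last one.

Fix a long edge $e$. For $1<i<q$, call $H_i$ \emph{crossed} if $e$ jumps all its regions.
Call $H_i$ \emph{grazed} if it is not crossed, but $e$ jumps its first or its last region and, if that region is full, spans its run.
This region is then unique, and it is selected for only one outcome of the coin.
Let $Z_e$ be three times the expected number of events of type (E1) or (E3) that $e$ skips. By \eqref{prob},
\begin{equation}\label{crude}
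Z_e\le\sum_{H_i\text{ crossed}}(1+\tfrac12h_i)+\sum_{H_i\text{ grazed}}(\tfrac12+\tfrac14h_i).
\end{equation}
Let $h(e)$ be the number of heavy critical witnesses containing $e$. We claim that
\begin{equation}\label{fine}
Z_e\le|\{\text{crossed blocks}\}|+\tfrac34|\{\text{grazed blocks}\}|+\tfrac12(h(e)-1)^+ .
\end{equation}
This follows from \eqref{crude} unless $h(e)\ge1$ and each of these $h(e)$ witnesses is the left witness of a crossed block.
In that case let $H_j$ be the last crossed block. Then $h_{j+1}=0$.
Suppose that $H_j$ and $H_{j+1}$ are both closed, which has probability $\frac16$.
Let $i\le j$ be maximal such that $H_{i-1}$ is open or $h_i=1$.
Then $H_i$ is crossed, event $i-1$ occurs, and \eqref{crude} counts it as skipped.
However, none of the events $i,\dots,j$ occurs, so the segment also contains the selected region of $H_{j+1}$.
If $H_{j+1}$ is not grazed, the event is not skipped, and we can subtract $\frac12$ from \eqref{crude}.
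If $H_{j+1}$ is grazed, we can subtract $\frac14$, and $H_{j+1}$ contributes only $\frac12$ instead of $\frac34$. This proves \eqref{fine}.

In every crossed block, $e$ jumps a broken region.
In every grazed block, $e$ jumps a region that is not full, or it spans the run $R$ of the first or last region.
If this is the first region of $H_i$, then the left witness of $H_i$ is the last present witness of $G_{i-1}$, so the last witness of $R$ has toll $\frac34\omega_R$.
The other case is symmetric, and no toll is used for two blocks. Therefore
\[ \sum_{e\text{ long}}x_eZ_e\le\sum_{I\text{ not full}}\omega(I)+\sum_{G\text{ inner}}\toll_G+\tfrac12\sum_ex_e(h(e)-1)^+ . \]
Apply \eqref{pair} to consecutive heavy critical witnesses. This bounds the last term by $\sum(\frac12-d_j)$, summed over all heavy critical $B_j$.
Each of these witnesses contributes $\frac16$ to \eqref{count}, which leaves $d_j-\frac13$.
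\end{proof}

The remaining inequality involves neither the tree nor the marks. We postpone its proof to Section \ref{sec:balance}.

\begin{lemma}\label{balance}
$w(E\setminus A)-(k-1)-\exc-\sum_{I\text{ not full}}\omega(I)\ \ge\ -\Gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Lemmas \ref{treecost}, \ref{gain} and \ref{balance} yield
\[ \Ex\bigl(|S\setminus A|-\gain(\tau)\bigr)\le w(E\setminus A) \]
for every $\tau\ge0$. Both $S$ and $w$ use only short edges. So integrating over $\tau$ gives
$\Ex\bigl(c(S)-\int_0^\infty\gain(\tau)\,d\tau\bigr)\le c(w)$.
By Lemma \ref{delete}, the cheapest of our tours costs at most $c(w)+c(y)=\frac32c(x)$.
\end{proof}

\section{Computing the Balance}\label{sec:balance}

We now prove Lemma \ref{balance}. We distribute its left-hand side among the witnesses and then treat each gap separately.
All arguments in this section are symmetric in left and right.

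\subsection{Shares}

For a part $K$ of a region $I$, let
\[ f(K):=|K|-1-x(A\cap E[K]),\qquad \tilde f(K):=f(K)-p(I)(\kappa(K)-1),\qquad \varphi(K):=\tfrac12x(\delta(K))-1 . \]
The LP constraints and \eqref{pbound} give
\begin{equation}\label{fbounds}
f(K)\ge\varphi(K)\ge0,\qquad f(K)\ge\kappa(K)-1,\qquad \tilde f(K)\ge(1-p(I))(\kappa(K)-1)\ge\tfrac12(\kappa(K)-1).
\end{equation}
We have
\[ x(E\setminus A)-(k-1)=n-k-x(A)=\sum_Kf(K)+\sum_j\bigl(\nu_j-x(A\cap B_j)\bigr), \]
and $r(E\setminus A)=\sum_jr(B_j\setminus A)-\sum_I\omega(I)$ by Lemma \ref{cover}.
So the left-hand side in Lemma \ref{balance} equals $\sum_{j=1}^\ell F(I_j)+\sum_{j=0}^\ell\beta_j$, where
\begin{align*}
F(I_j)&:=\sum_{K\text{ part of }I_j}\tilde f(K)-(\bar d_{j-1}+\bar d_j)(\lambda(I_j)-1)^++\omega(I_j)\,[I_j\text{ full}],\\
\beta_j&:=\nu_j-x(A\cap B_j)-r(B_j\setminus A)-\tfrac16(\nu_j-1)^+\,[B_j\text{ critical}]\\
&\phantom{:}=\nu_j-2+2d_j+w(B_j\setminus A)-\tfrac16(\nu_j-1)^+\,[B_j\text{ critical}].
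\end{align*}

When we discuss one witness $B=\delta(U)$, we drop the index from $d,\bar d,M,\nu,\beta$. For a part $K$ of a region $I$ next to $B$, put
\[ z:=x(B\setminus\delta(K)),\qquad \alpha:=1-d-z=x(B\cap\delta(K))-1+d,\qquad \gamma:=d(U\triangle K)\le\tfrac12 . \]
In this subsection, primes refer to the other witness of $I$. Expanding $x(\delta(U\triangle K))$ and the constraint $x(\delta(I\setminus K))\ge2$ gives
\begin{equation}\label{phi}
\varphi(K)=\alpha-\gamma=\alpha'-\gamma',\qquad\text{and}\qquad \varphi(K)\ge\alpha+\alpha'+\omega(I)\ \text{ if }K\ne I .
\end{equation}

A part is \emph{attached} at a witness of its region if its cluster has vertices on both sides of that witness.
It is an \emph{end part} if it is attached at exactly one witness, and a \emph{through part} if it is attached at both.
Each end part $K$ gives $\tilde f(K)$ to the witness at which it is attached.
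In addition, every unbroken region $I$ gives the following \emph{share} to each of its two witnesses $B$.
In (R3)--(R5), $I$ is mixed and has exactly one through part $K$.

\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{l|l|l}
type & condition & share of $B$\\\hline
(R1) & $I$ is full & $\frac12-d$\\
(R2) & $\lambda(I)\ge2$ & $\frac12\sum_{K\text{ through}}\tilde f(K)-\bar d\,(\lambda(I)-1)$\\
(R3) & $\kappa(K)=1$ & $\max\{\frac12\alpha,\ \alpha-\frac12\gamma^+,\ -\frac14\}$\\
(R4) & $\kappa(K)\ge2$, a witness of $I$ is critical & $\frac16$ if $B$ is critical, else $\frac7{12}-\bar d$\\
(R5) & $\kappa(K)\ge2$, no witness of $I$ is critical & $\frac12\alpha$\\\hline
\end{tabular}
\end{center}
A region of type (R5) also sets aside a \emph{reserve} of $\frac12-p(I)+\frac12\omega(I)\ge0$.

\begin{lemma}\label{shares}
No region $I$ gives away and sets aside more than $F(I)$ in total.
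\end{lemma}

\begin{proof}
This is clear for broken regions and for (R2).
If $\kappa(K)\ge2$, then $\tilde f(K)\ge1-\bar d-\bar d'$ by \eqref{pbound} and \eqref{fbounds}. This settles (R4), and (R1) with $\kappa(I)\ge2$.
For (R1) with $\kappa(I)=1$, use $\varphi(I)+\omega(I)=1-d-d'$.
For (R5), averaging \eqref{fbounds} and \eqref{phi} gives $f(K)\ge\frac12(\kappa(K)-1)+\frac12(\alpha+\alpha'+\omega(I))$, which suffices.

For (R3) we have $\tilde f(K)\ge\varphi(K)$. By \eqref{fbounds} and \eqref{phi}, $\varphi(K)$ is at least each of
\[ 0,\qquad \alpha+\alpha',\qquad (\alpha-\tfrac12\gamma)-\tfrac12\gamma, \]
and hence at least each of their pairwise averages
\[ \tfrac12\alpha+\tfrac12\alpha',\qquad \tfrac12\alpha-\tfrac12\gamma,\qquad (\alpha-\tfrac12\gamma)+\tfrac12\alpha' . \]
As $\gamma\le\gamma^+\le\frac12$, these bounds and their mirror images cover all nine combinations of the two maxima.
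\end{proof}

Let $\val(B)$ be $\beta$ plus everything that $B$ receives.
By Lemma \ref{shares}, it suffices to show that all values and reserves add up to at least $-\Gamma$.

\subsection{The Value of a Witness}

A heavy witness has $\val(B)=-d$. We turn to the others.

\begin{lemma}\label{many}
If $\nu\ge2$, then $\val(B)\ge0$.
\end{lemma}

\begin{proof}
No region next to $B$ is full. If $B$ is critical, each side gives at least $-\frac14(\nu-1)$. So
$\val(B)\ge\nu-2+\frac23-(\frac16+\frac12)(\nu-1)\ge0$.

Let $B$ be noncritical. For the $\nu$ clusters $W$ that cross $B$, put $a_W:=x(A\cap B\cap E[W])$. Then
\[ \textstyle\sum_Wa_W<2,\qquad \beta\ge\sum_W(1-a_W)-d,\qquad \beta\ge\nu-2+2d\ge2\bar d(\nu-1). \]
Let the \emph{contribution} of a side be $\frac12\beta$ plus what $B$ receives from that side.
Call a side \emph{weak} if its region has type (R3) or (R5). The other sides have nonnegative contribution.
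On a weak side, let $W_0$ be the cluster of the through part. Then $\alpha\ge a_{W_0}-1+d$, so the contribution is at least
\begin{equation}\label{weak}
\sum_{W\ne W_0}\bigl(\tfrac12(1-a_W)+\tilde f(K_W)\bigr),
\end{equation}
where $K_W$ is the end part of $W$ on this side.

Suppose that a term of \eqref{weak} is negative, say $\Delta:=\frac12(a_W-1)-\tilde f(K)>0$ with $K=K_W$.
Then $W$ is the only cluster with $a_W>1$, and $\kappa(K)=1$ by \eqref{fbounds}.
By \eqref{phi}, $\tilde f(K)\ge a_W-\frac32$. Together with $\tilde f(K)\geq0$ this gives $\Delta\le\frac14$.
Let $K'$ be the part of $W$ on the other side of $B$. Then
\begin{equation}\label{borrow}
\tilde f(K)+\tilde f(K')\ge a_W-1 .
\end{equation}
This follows from $x(E[K\cup K'])\le|K\cup K'|-1$ if $\kappa(K')=1$, and from $\tilde f(K')\ge\frac12$ otherwise.

It remains to see that the other side contributes at least $\Delta$.
If it is broken or has type (R2), it contributes at least $\frac12\tilde f(K')$, which is at least $\Delta$ by \eqref{borrow}.
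For type (R4) it contributes at least $\frac13$.
If it is weak and $K'$ is an end part, use \eqref{weak} and \eqref{borrow}.
If it is weak and $K'$ is its through part, then \eqref{weak} has a term for another cluster $W'$, and $\frac12(1-a_{W'})\ge\frac12(a_W-1)\ge\Delta$.
\end{proof}

Now let $\nu=1$. We call $B$ a \emph{port} if it lies between a broken and a full region,
a \emph{loose end} if it lies between a broken and a mixed region, and a \emph{junction} if it lies between a full and a mixed region.

\begin{lemma}\label{one}
Let $\nu=1$.
\begin{enumerate}\itemsep0pt
\item[(a)] If $B\in\{B_0,B_\ell\}$, or if no region next to $B$ is broken, then $\val(B)\ge0$.
\item[(b)] If $B$ lies between two broken regions, then $\val(B)\ge-\frac13M$.
\item[(c)] A loose end next to type (R3) or (R4) has $\val(B)\ge-\frac16M$.
Next to type (R5) it has $\val(B)\ge-\frac14$, and even $\val(B)\ge-\frac5{24}$ if the other witness of the broken region has deficiency less than $\frac18$.
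\item[(d)] A junction next to type (R3) has $\val(B)\ge\frac12(1-\gamma^+)-d$, where $\gamma$ refers to the through part of the mixed region.
A noncritical junction next to type (R4) has $\val(B)\ge\frac1{12}$.
\item[(e)] For every port there are $\sigma,\rho\ge0$ with $\val(B)\ge\sigma-\rho$ and $\rho\le\min\{d,\frac12-d+\sigma\}$ such that the following holds.
Let $B=\delta(U)$ be the left end of its gap, say, and let $L$ be a set of edges spanning its run.
Then $x(L)\le\sigma+\frac12-d(U')$ for every $s$-$t$-set $U'\supseteq U$ with $L\subseteq\delta(U')$.
If the right end is a port with parameter $\sigma'$ and the edges of $L$ span its run too, then $x(L)\le\sigma+\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Here primes refer to the other side of $B$. Let $K$ and $K'$ be the parts of the crossing cluster next to $B$.
Write what $B$ receives from the two sides as $\frac12-d+u$ and $\frac12-d+u'$. (The outer side of $B_0$ or $B_\ell$ has $u=0$.) Then
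\[ \val(B)=\bar w+u+u',\qquad\text{where }\bar w:=w(B\setminus A). \]
Let $z_0:=x(B\setminus(\delta(K)\cup\delta(K')))$. All edges of $A\cap B$ join $K$ to $K'$, and $r(B)=d$. Hence
\[ \bar w\ge(z+z'-z_0-d)^+\ge(z-d)^+ . \]
From the table, \eqref{fbounds} and \eqref{phi} we read off the following bounds.
\begin{itemize}\itemsep0pt
\item Type (R1) has $u=0$. Type (R4) has $u\ge0$, and $u\ge\frac1{12}$ if $B$ is not critical.
\item Types (R3) and (R5) have $u\ge\frac12(d-z)$. Type (R3) also has $u\ge\frac12(1-\gamma^+)-z$.
\item A broken side has $u\ge d-\frac12$. If $\kappa(K)\ge2$, it has $u\ge d$.
If $\kappa(K)=1$, it has $u\ge\sigma-z$ with $\sigma:=\frac12-\gamma\ge0$; moreover $z\le\frac12-d+\sigma$, since $\varphi(K)\ge0$.
\end{itemize}
In particular, $u+\frac12\bar w\ge0$ on every unbroken side. This gives (a) and (d).

Suppose next that a broken side has $\kappa(K)\ge2$. Then $\val(B)\ge0$, since $\bar w+u'\ge-d$ in all cases.
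This gives (b) and (c). For (e) take $\sigma:=d$ and $\rho:=0$, and note that $x(L)\le d$.
From now on the unprimed side is broken, and $\kappa=1$ on every broken side.

(b) By \eqref{pair}, $z_0\le\sigma+\sigma'$, so $\val(B)\ge\sigma+\sigma'-z_0-d\ge-d$.
Also $\val(B)\ge2d-1$, and $\min\{d,1-2d\}\le\frac13M$.

(e) Let $\rho:=\min\{z,d\}$. Then $\bar w+u\ge\sigma-\rho$. Since $L\subseteq\delta(U\setminus K)$, the first bound on $x(L)$ is \eqref{pair}.
If the part in the broken region at the right port is connected, the second bound is the case where $U'$ is the $s$-$t$-set of that port together with this part.
Otherwise $x(L)\le\sigma'$.

(c) For (R3), \eqref{pair} gives $z_0\le\sigma+\frac12-\max\{d,\gamma'\}$. Hence
\[ \val(B)\ge\sigma+\tfrac12(1-(\gamma')^+)-z_0-d\ge\max\{d,\gamma'\}-\tfrac12(\gamma')^+-d\ge-\tfrac12d . \]
Also $\val(B)\ge u\ge d-\frac12$, and $\min\{\frac12d,\frac12-d\}\le\frac16M$.

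For (R4), $\val(B)\ge u'+\sigma-\min\{z,d\}\ge u'-\min\{d,\frac12-d\}$.
This is at least $-\frac16$ if $B$ is critical, and at least $\frac1{12}-\frac14M\ge-\frac16M$ otherwise.

For (R5), $\val(B)\ge u+\frac12\bar w\ge\sigma-\frac12(z+d)\ge\frac12\sigma-\frac14$.
Let $d^-$ be the deficiency of the other witness of the broken region. As $r$ vanishes inside regions,
\[ \tfrac12-\sigma=\gamma\le r(\delta(U\triangle K))\le\min\{z,d\}+d^-\le\tfrac14+\tfrac12\sigma+d^- . \]
So $d^-<\frac18$ implies $\sigma\ge\frac1{12}$.
\end{proof}

\subsection{Spending the Reserves}

Suppose that exactly one end of an inner gap $G$ is a port, with parameter $\sigma$. We call the other end of $G$ its \emph{far end} and put
\[ \eta:=\tfrac12(\omega_G-\sigma-\tfrac16)^+ . \]
The run of the port ends in a junction. The \emph{load} of this junction is its toll plus $\eta\,[\text{the far end is present}]$.
The load of any other junction is its toll, and for those we put $\eta:=0$.

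A witness with positive toll is absent, and $\omega_R\le d$. So every toll is at most $\frac3{16}$, and its expectation is at most $\frac34d(1-M)$.
At a junction, let $\gamma$ refer to the through part of the mixed region. Then $\omega_G\le d$ and Lemma \ref{one}(e) give
\begin{equation}\label{eta}
\eta\le\tfrac12\bigl(\min\{d,\ \tfrac12-d,\ \tfrac12-\gamma\}-\tfrac16\bigr)^+\le\tfrac1{24}.
\end{equation}

Consider a region $I$ of type (R5). Suppose that $p(I)$ is the probability of being the first region of a core; the other case is symmetric.
Let $B^*$ be the witness that precedes the left witness of $I$. It exists because $B_0$ is critical.
If both witnesses of $I$ are present, then $I$ is a block. It begins a core if it is closed and the previous block is open.
If both blocks are closed, it begins a core only if $B^*$ is absent, and then for only one outcome of the coin.
By \eqref{prob}, the reserve of $I$ is therefore at least $\Ex\psi+\frac12\omega(I)$, where $\psi$ depends on $\theta$ as follows.
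\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{l|c|c|c|c}
present witnesses of $I$ & none & one & both, $B^*$ present & both, $B^*$ absent\\\hline
$\psi$ & $\frac12$ & $\frac14$ & $\frac16$ & $\frac1{12}$
\end{tabular}
\end{center}
A gap is \emph{exceptional} if it consists of one region of type (R5) and two loose ends.

\begin{lemma}\label{reserve}
In a gap that is not exceptional, the reserves can be added to the values in such a way that every loose end has value at least $-\frac16M$
and every junction has value at least its expected load.
\end{lemma}

\begin{proof}
Each of these witnesses is next to exactly one mixed region $I$, which has type (R3), (R4) or (R5).
For the first two types, Lemma \ref{one}(c) settles the loose ends, and we only consider a junction.

\medskip\noindent{\bf Case 1:} type (R3).
The expected toll is at most $(\frac14-d)^+$. If $\eta=0$, we are done by Lemma \ref{one}(a) and (d).
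Otherwise $d,\gamma<\frac13$ by \eqref{eta}. Then $\val(B)\ge\frac13-d$, which suffices because $\eta\le\min\{\frac1{24},\frac13-d\}$.

\medskip\noindent{\bf Case 2:} type (R4).
A critical junction has load zero. Any other has value at least $\frac1{12}$ and expected toll at most $\frac34d(1-M)\le\frac3{64}$.
If $\eta>0$, then $d>\frac16$, so the expected toll and $\eta$ are both at most $\frac1{24}$.

\medskip\noindent{\bf Case 3:} type (R5), and no witness of $I$ is a loose end.
The loads at $I$ add up to at most $\frac1{24}$ plus $\frac3{16}$ for each absent witness of $I$. This is at most $\psi$.

\medskip\noindent{\bf Case 4:} type (R5), and exactly one witness $B$ of $I$ is a loose end.
Let $B'$ be the other one; if it is not a junction, give it load zero. By Lemma \ref{one}(c), it suffices to cover the expectation of the demand
\[ \tfrac14-\tfrac16\,[B\text{ present}]+\text{load of }B' . \]
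If $\eta>0$ at $B'$, then $B$ is the far end. Moreover, $B'$ has positive toll only if both $B$ and $B'$ are absent.
So the demand is at most $\frac7{16}$ if both are absent, at most $\frac14$ if only $B'$ is present, and at most $\frac1{12}+\eta\le\frac18$ if $B$ is present.

Thus the demand exceeds $\psi$ only if $\eta>0$, $B$ and $B'$ are present, and $B^*$ is absent. The shortfall is then at most $\frac1{24}$.
If all three are present, there is a surplus of at least $\frac1{24}$.
If $B^*$ has deficiency at least $\frac18$, it is present for all $\theta\le\frac12$, so the surplus is at least as likely as the shortfall.
Otherwise $B^*$ is not in the run of $B'$, whose witnesses have deficiency at least $\omega_G>\frac16$.
Then $B^*$ is the other witness of the broken region, and Lemma \ref{one}(c) provides the missing $\frac1{24}$.
\end{proof}

\subsection{Summing over a Gap}

Let $\val(G)$ be the sum of all values and reserves in a gap $G$.

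If no region is broken, there is a single gap, and $\val(G)\ge0$ by Lemmas \ref{many} and \ref{one}(a).
Otherwise there are two outer gaps. In each of them only the end next to the broken region can have negative value.
By Lemmas \ref{one}(e) and \ref{reserve}, $\val(G)\ge-\frac14$. So the first term of $\Gamma$ pays for the outer gaps.

Next let $G$ be an inner gap that consists of one witness. Then $\Ex b_G=\frac13M\ge\min\{d,\frac13\}$, and there is no toll.
By Lemmas \ref{many} and \ref{one}(b), $\val(G)+\Ex b_G\ge0$ unless the witness is heavy and critical.
In that case the sum is $\frac13-d$, which the last term of $\Gamma$ pays.

It remains to show
\begin{equation}\label{goal}
\val(G)+\Ex(b_G-\toll_G)\ge0
\end{equation}
for the inner gaps with two distinct ends.
An exceptional gap has no toll, and $\val(G)\ge-\frac12+\Ex\psi+\frac12\omega_G$.
Since $\psi+\frac12\omega_G+b_G\ge\frac12$ for every $\theta$, it satisfies \eqref{goal}.

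For any other gap, define the \emph{debt} of an end $B$ as
\[ \tfrac{\rho}{M}\,[B\text{ present}]+\text{toll of }B-\sigma\quad\text{if $B$ is a port},\qquad\qquad \tfrac16\,[B\text{ present}]\quad\text{otherwise.} \]
Let $D$ be the sum of the two debts. By Lemmas \ref{many}, \ref{one} and \ref{reserve}, inequality \eqref{goal} follows if, for every $\theta$,
\begin{equation}\label{last}
D\le b_G+\eta\,[\text{the far end is present}],
\end{equation}
where the last term appears only if there is exactly one port.

We have $\rho/M\le\frac14+\frac12\sigma$, and a present witness has no toll. So the debt of a port is at most $\frac14-\frac12\sigma$.
It is nonpositive if no witness of its run is present.
Hence \eqref{last} holds if no witness of $G$ is present, and we may assume $b_G\ge\frac13$.

\medskip\noindent{\bf Case 1:} there is no port. Then $D\le\frac13$.

\medskip\noindent{\bf Case 2:} there is one port.
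Then $D\le\frac14$, unless both the far end and a witness of the run of the port are present.
These are two different witnesses, and so
\[ D\le\tfrac5{12}-\tfrac12\sigma\le\tfrac12(1-\omega_G)+\eta=b_G+\eta . \]

\noindent{\bf Case 3:} there are two ports.
By Lemma \ref{one}(e), $\omega_G\le\sigma+\sigma'$.
If at least two witnesses are present, then $D\le\frac12-\frac12(\sigma+\sigma')\le b_G$.
Suppose that exactly one is present. If the ports belong to different runs, then $D\le\frac14$.
Otherwise $G$ is a single run.
If the present witness is not a port, then $D\le\frac32\omega_G-\sigma-\sigma'\le\frac16$.
If it is the port with parameters $d,\rho,\sigma$, then
\[ D\le\tfrac{\rho}{M}+\tfrac34\omega_G-\sigma-\sigma' . \]
For $d\le\frac13$ this is at most $\rho/M\le\frac13$.
For $d>\frac13$ we use $\rho-\sigma\le\frac12-d$ and $\omega_G-\sigma'\le\frac12-d$, both from Lemma \ref{one}(e), and get $D\le1-2d<\frac13$.

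\medskip
This proves \eqref{last}, and with it Lemma \ref{balance}. \qed

\section{Conclusion}

The factor $\frac32$ in Theorem \ref{main} cannot be improved.
We do not know whether the simpler algorithms of An, Kleinberg and Shmoys [2015] or Seb\H{o} and van Zuylen [2019] attain it as well.

For the more general $T$-tour problem, Traub [2020] bounded the integrality ratio by $\frac{11}7$.
There the narrow cuts need not form a chain, and both Lemma \ref{cover} and our coloring rely on one.
It would be interesting to see whether the method extends to that setting.

\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item An, H.-C., Kleinberg, R., and Shmoys, D.B. [2015]: Improving Christofides' algorithm for the $s$-$t$ path TSP. Journal of the ACM 62, Article 34.
\item Christofides, N. [1976]: Worst-case analysis of a new heuristic for the travelling salesman problem. Technical Report 388, Carnegie Mellon University.
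\item Edmonds, J., and Johnson, E.L. [1973]: Matching, Euler tours and the Chinese postman. Mathematical Programming 5, 88--124.
\item Gao, Z. [2013]: An LP-based $\frac32$-approximation algorithm for the $s$-$t$ path graph traveling salesman problem. Operations Research Letters 41, 615--617.
\item Gottschalk, C., and Vygen, J. [2018]: Better $s$-$t$-tours by Gao trees. Mathematical Programming 172, 191--207. arXiv:1511.05514.
\item Hoogeveen, J.A. [1991]: Analysis of Christofides' heuristic: some paths are more difficult than cycles. Operations Research Letters 10, 291--295.
\item Karlin, A.R., Klein, N., and Oveis Gharan, S. [2021]: A (slightly) improved approximation algorithm for metric TSP. Proceedings of STOC 2021, 32--45.
\item Seb\H{o}, A. [2013]: Eight-fifth approximation for the path TSP. Proceedings of IPCO 2013, 362--374.
\item Seb\H{o}, A., and van Zuylen, A. [2019]: The salesman's improved paths through forests. Journal of the ACM 66. arXiv:1604.02486.
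\item Seb\H{o}, A., and Vygen, J. [2014]: Shorter tours by nicer ears: 7/5-approximation for the graph-TSP, 3/2 for the path version, and 4/3 for two-edge-connected subgraphs. Combinatorica 34, 597--629.
\item Traub, V. [2020]: Improving on best-of-many-Christofides for $T$-tours. Operations Research Letters 48. arXiv:2009.09743.
\item Traub, V., and Vygen, J. [2019a]: Approaching $\frac32$ for the $s$-$t$-path TSP. Journal of the ACM 66. arXiv:1707.03992.
\item Traub, V., and Vygen, J. [2019b]: An improved upper bound on the integrality ratio for the $s$-$t$-path TSP. Operations Research Letters 47. arXiv:1808.10734.
\item Traub, V., Vygen, J., and Zenklusen, R. [2020]: Reducing path TSP to TSP. Proceedings of STOC 2020.
\item Vygen, J. [2016]: Reassembling trees for the traveling salesman. SIAM Journal on Discrete Mathematics 30, 875--894.
\item Wolsey, L.A. [1980]: Heuristic analysis, linear programming and branch and bound. Mathematical Programming Study 13, 121--134.
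\item Zenklusen, R. [2019]: A 1.5-approximation for path TSP. Proceedings of SODA 2019. arXiv:1805.04131.
\item Zhong, X. [2020]: Slightly improved upper bound on the integrality ratio for the $s$-$t$ path TSP. Operations Research Letters 48. arXiv:2004.07217.
\end{list}
}

\end{document}
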